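\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}

\title{Smooth foliations approximating a taut foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Most constructions of taut foliations on $3$-manifolds give foliations which are only continuous in the transverse direction. We show that a cooriented minimal foliation of a closed oriented $3$-manifold can be $C^0$-approximated by $C^\infty$-foliations unless it is homeomorphic to the weak stable foliation of an Anosov flow. There is a corresponding statement for all foliations without an invariant transverse measure. As an application we show that a closed hyperbolic $3$-manifold with a cooriented taut topological foliation carries a taut $C^\infty$-foliation or an Anosov flow.
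\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

This paper asks when a taut foliation of a closed $3$-manifold can be replaced by a smooth one. All manifolds are connected and oriented, and all foliations are cooriented; further conventions are in Section~\ref{s:conv}. Much of foliation theory requires some transverse smoothness. An example is the following link with contact topology.

\begin{thm}[Eliashberg--Thurston \cite{ET}, Vogel \cite{Vo}]\label{t:etv}
Let $\FF$ be a $C^2$-foliation of a closed $3$-manifold which has no sphere or torus leaf and is not a foliation by planes or by cylinders. Then $\FF$ can be $C^0$-approximated by positive contact structures, and all sufficiently good approximations are isotopic.
\end{thm}

Foliations built from branched surfaces, from laminations or from group actions on the line are usually not of class $C^2$. One response is to weaken the hypotheses of each theorem separately. For the existence part of Theorem~\ref{t:etv} this was done by J.~Bowden \cite{Bo} and by W.~Kazez and R.~Roberts \cite{KR}. For uniqueness there is a $C^1$-version by J.~Bowden and T.~Massoni \cite{BM}.

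The other response is to improve the foliation. By a theorem of D.~Calegari \cite{Ca1} the leaves can always be made smooth. The transverse structure cannot, as Denjoy's examples show, so the foliation itself has to be changed. On graph manifolds even the existence of a foliation without compact leaves depends on the regularity \cite{BNR}. In the positive direction, D.~Gabai \cite{Ga} constructed taut $C^\infty$-foliations on all closed irreducible atoroidal manifolds with $b_1>0$. We know of no earlier general result for rational homology spheres.

We call a foliation $\FF$ {\em approximable} if every $C^0$-neighbourhood of $T\FF$ contains the tangent plane field of a $C^\infty$-foliation. A foliation is {\em minimal} if all its leaves are dense.

\begin{thm}\label{t:minimal}
Let $\FF$ be a minimal foliation of a closed $3$-manifold $M$, with smooth leaves and no assumption on its transverse regularity. Then at least one of the following holds.
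\begin{itemize}
\item[(i)] $\FF$ is approximable.
\item[(ii)] A homeomorphism of $M$ maps $\FF$ to the weak stable foliation of a transitive Anosov flow.
\end{itemize}
\end{thm}

The approximating foliations in (i) are automatically taut. For the existence problem on atoroidal manifolds no minimality assumption is needed.

\begin{thm}\label{t:exist}
Let $M$ be a closed irreducible $3$-manifold without embedded incompressible tori, for example a hyperbolic manifold. If $M$ carries a taut topological foliation, then it carries a taut $C^\infty$-foliation or a transitive Anosov flow.
\end{thm}

Anosov flows are natural exceptions, since E.~Ghys \cite{Gh} showed that an Anosov flow whose weak foliations are $C^2$ is topologically equivalent to an algebraic one. We do not decide here which Anosov foliations are approximable. Our theorems say that there is no other exception.

Both results follow from a statement about minimal sets. If $\FF$ has no invariant transverse measure, then its leaves carry a continuous family of hyperbolic metrics \cite{Can}. We fix such a family.

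\begin{defn}\label{d:fan}
A {\em fan} on a minimal set $\Lambda$ is a continuous unit vector field on $\Lambda$, tangent to the leaves, whose lift to the universal cover of each leaf points everywhere to one and the same ideal point.
\end{defn}

If $\Lambda$ has a fan, then the fundamental group of each of its leaves fixes an ideal point. Hence the leaves of $\Lambda$ are planes and annuli.

\begin{thm}\label{t:general}
Let $\FF$ be a foliation of a closed $3$-manifold without an invariant transverse measure. If no minimal set of $\FF$ has a fan, then $\FF$ is approximable.
\end{thm}

\subsection{Some ideas for the proof}

A {\em handle} is a compact surface of genus one with one boundary component which lies in a leaf and has trivial holonomy. We first show that a foliation is approximable if all its leaves accumulate on handles.

For this we smooth $\FF$ on the $2$-skeleton of a triangulation. This creates a small holonomy around each tetrahedron. We transport these errors along the leaves to the handles, where they are absorbed because they are products of two commutators. The transport is modelled on the ribbons of T.~Vogel \cite{Vo}, who uses them to give the holonomy around a polyhedron a definite sign. The use of triangulations goes back to W.~Thurston \cite{Th1}, and commutators are used in a similar way near compact leaves in \cite{Ga}.

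The main problem is to create handles. One can perturb $\FF$ by shearing it along a thin transverse strip whose two ends spiral towards a loop $\gamma$ with contracting holonomy. Such a shear closes up paths in leaves. However, the new loops may lie outside the new minimal set, and then they are useless. We show that a handle can be created in the leaf of $\gamma$ itself if both sides of the strip can be reached from $\gamma$ without crossing the strip.

If this is impossible for every strip, then the direction towards $\gamma$ extends continuously to the minimal set and yields a fan. The passage from a fan to an Anosov flow is close to arguments of Calegari \cite{Ca2} and of T.~Barthelm\'e, S.~Fenley and R.~Potrie \cite{BFP}.

\subsection{Organization of the paper}

Section~\ref{s:prelim} fixes conventions and provides contracting loops. Foliations with handles are smoothed in Section~\ref{s:handles}, and handles are created in Section~\ref{s:create}. Theorem~\ref{t:general} is proved in Section~\ref{s:fan} and Theorem~\ref{t:minimal} in Section~\ref{s:anosov}. Section~\ref{s:appl} contains the proof of Theorem~\ref{t:exist} and further consequences.

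\section{Preliminaries}\label{s:prelim}

\subsection{Foliations and minimal sets}\label{s:conv}

Unless it is called topological, a foliation has smooth leaves whose plaques vary continuously in the $C^\infty$-topology. Every topological foliation of $M$ is isotopic to such a foliation \cite{Ca1}.

We fix a smooth flow positively transverse to $\FF$. A {\em transversal} is a segment of a flow line. Sliding a path or a compact simply connected subset of a leaf along the flow gives its {\em parallel copies} in nearby leaves. Invariant transverse measures are non-zero and finite on compact transversals. A compact leaf defines such a measure.

We use the following standard facts, see \cite{Ca3,CC}.
\begin{itemize}
\item[(a)] If $\FF$ has no compact leaf, then every point lies on a smooth closed curve transverse to $\FF$. Thus $\FF$ and all foliations with nearby tangent planes are taut. The leaves are $\pi_1$-injective, and a transversal in the universal cover $\widetilde M$ meets each leaf at most once.
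\item[(b)] Let $\Lambda$ be a minimal set which is not a compact leaf, and let $J$ be an open transversal meeting $\Lambda$. Then $J\cap\Lambda$ has no isolated point, and every sufficiently large ball in a leaf of $\Lambda$ meets $J$. In particular, if a compact set is removed from a leaf of $\Lambda$, then every unbounded component of the remainder meets $J$.
\item[(c)] (Candel \cite{Can}) If $\FF$ has no invariant transverse measure, then the leaves have metrics of curvature $-1$ which vary continuously in the $C^\infty$-topology.
\end{itemize}
The injectivity radius in (c) is bounded below, so the leaves have no cusps. A non-compact leaf with non-trivial finitely generated fundamental group is therefore the union of a compact convex core and finitely many funnels. The core contains all closed geodesics.

\subsection{Contracting loops}

In the rest of this section $\FF$ has no invariant transverse measure and $\Lambda$ is a minimal set. The next statements are topological forms of Sacksteder's theorem, cf.~\cite{Bo,DKN}. We prove the versions we need.

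\begin{lem}\label{l:contract}
Every point $x\in\Lambda$ lies in an open transversal $J$ which can be mapped by holonomy into any given open transversal meeting $\Lambda$.
\end{lem}

\begin{proof}
Let $\tau$ be a finite family of compact transversals whose interiors meet all leaves. For an open transversal $J\ni x$ and a compact transversal $A$, let $N_J(A)$ be the supremum of the number of pairwise disjoint holonomy images of $J$ in $A$. This quantity is invariant under holonomy. When $A$ is cut into two intervals, it is additive up to an error of $1$. Hence $N_J(A)\le C_A(N_J(\tau)+1)$ with $C_A$ independent of $J$. The leaf through $x$ is not compact, so $N_J(\tau)\to\infty$ as $J$ shrinks to $x$.

Suppose that $N_J(\tau)$ is always finite. Then an ultralimit of $N_J(A)/N_J(\tau)$ is an additive, non-zero, holonomy invariant function of $A$. Along each flow line it is the increment of a monotone function. The corresponding Stieltjes measures form an invariant transverse measure, which is impossible.

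So some $J$ has arbitrarily short holonomy images. They meet $\Lambda$ and accumulate at a point of $\Lambda$. The leaf of this point meets the given transversal, and the claim follows.
\end{proof}

Of course $J$ may be replaced by any smaller transversal around $x$.

\begin{cor}\label{c:pingpong}
Let $J$ be as in Lemma~\ref{l:contract} and let $\widetilde J$ be a lift to $\widetilde M$. There are deck transformations $g_1,g_2$, represented by loops in $\Lambda\cup J$, such that each $g_i$ preserves a leaf of $\widetilde\Lambda$ through $\widetilde J$, and $g_1^a\ne g_2^b$ for all $(a,b)\ne(0,0)$.
\end{cor}

\begin{proof}
Choose disjoint compact intervals $J_1,J_2\subset J$ whose interiors meet $\Lambda$, and holonomy maps $J\to J_i$. Identify $J$ with the set of leaves through $\widetilde J$. Then these maps are induced by deck transformations $g_i$. The iterates of a point of $\Lambda\cap J$ under $g_i$ converge to a fixed point in $\Lambda$. Finally, $g_1^a(J)$ and $g_2^b(J)$ are disjoint for $a,b>0$, and no non-empty positive word in $g_1,g_2$ maps $J$ onto itself.
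\end{proof}

\begin{defn}
A loop in a leaf of $\Lambda$ is {\em active} if its holonomy moves points of $\Lambda$ arbitrarily close to the base point. A {\em contracting loop} is an oriented simple closed geodesic in $\Lambda$ whose holonomy is a topological contraction on a side from which $\Lambda$ accumulates on it.
\end{defn}

\begin{lem}\label{l:loop}
If a leaf $L\subset\Lambda$ contains an active loop, then it contains a closed geodesic $c$ such that every neighbourhood of $c$ in $M$ contains a contracting loop. In particular, $\Lambda$ contains a contracting loop.
\end{lem}

\begin{proof}
The loops which are not active form a normal subgroup of $\pi_1(L)$. Since $\pi_1(L)$ is normally generated by simple loops, there is an active simple closed geodesic $c$.

Let $y\in\Lambda$ be a point near $c$ which is moved by the holonomy, and orient $c$ so that $y$ moves towards $c$. The iterates of $y$ converge to a fixed point. The parallel copy of $c$ through this point is a simple closed curve with small curvature, and the geodesic next to it is a contracting loop.

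Active loops exist: in the proof of Corollary~\ref{c:pingpong}, iterate $g_1$ on a point of $\Lambda\cap J_2$ and take the loop through the limit point.
\end{proof}

\subsection{Spirals}

Let $\gamma$ be a contracting loop. Short transversals on the contracting side form an annulus bounded by $\gamma$ and by a curve transverse to $\FF$. Apart from $\gamma$, the leaves of the induced foliation on this annulus are rays which converge to $\gamma$ in $M$. We call them the {\em spirals} of $\gamma$. If the annulus is thin enough, they have the following properties.
\begin{itemize}
\item[(S1)] The geodesic curvature of a spiral is smaller than $1/2$ and tends to $0$ along it. Thus spirals are uniform quasi-geodesics.
\item[(S2)] Every spiral is properly embedded in its leaf, and a compact subset of a leaf meets only finitely many spirals.
\item[(S3)] If $K$ is a compact subset of a leaf $L\subset\Lambda$, then every unbounded component of $L\setminus K$ contains infinitely many spirals.
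\end{itemize}
Property (S2) holds because a small plaque meets the annulus in at most one arc. For (S3), apply (b) to infinitely many disjoint transversals meeting $\Lambda$ inside one fundamental domain of the holonomy, and use (S2).

\section{Foliations with handles}\label{s:handles}

In this section we prove the following result.

\begin{prop}\label{p:handles}
Assume that $\FF$ has finitely many minimal sets, that none of them is a compact leaf, and that each of them contains a handle. Then $\FF$ is approximable.
\end{prop}

\subsection{Adapted triangulations}

By Thurston's jiggling lemma \cite{Th1} there are arbitrarily fine triangulations in general position with respect to $T\FF$. For such a triangulation the coorientation orders the vertices of each simplex, and $\FF$ meets the simplex like the level sets of an affine function which is injective on the vertices. The leaves are cut into {\em normal discs}, which meet along {\em normal arcs}. The {\em long edge} of a simplex joins its first vertex to its last one.

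Near each vertex $v$ choose a continuous first integral $z_v$ of $\FF$, increasing along the flow, with $z_v(v)=0$. Identify each edge $e$ with an interval $[0,l_e]$ by an increasing homeomorphism which near each endpoint $v$ differs from $z_v$ by a constant. For a triangle $T$ with ordered vertices $0,1,2$, the normal arcs define a homeomorphism
$$
f_T:[0,l_{01}+l_{12}]\longrightarrow[0,l_{02}]
$$
from the two short edges to the long edge. It is a translation near both ends.

For any system $f'=(f'_T)$ of such homeomorphisms, the holonomy around a tetrahedron $\Delta$ with vertices $0,1,2,3$ is the homeomorphism
\begin{equation}\label{e:error}
E_\Delta=f'_{013}\circ(\id\cup f'_{123})\circ(f'_{012}\cup\id)^{-1}\circ(f'_{023})^{-1}
\end{equation}
of its long edge. We call $f'$ {\em flat} if $E_\Delta=\id$ for all $\Delta$. The system $f$ is flat. The next lemma is a variant of the principle that perturbations of the holonomy cocycle are realized by foliations, cf.~\cite{BH}.

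\begin{lem}\label{l:realize}
Let $U$ be a $C^0$-neighbourhood of $T\FF$ and let $\eta>0$ be small. There is $\delta>0$ with the following property. Suppose that a flat system $f'$ of $C^\infty$-diffeomorphisms is uniformly $\delta$-close to $f$ and agrees with $f$ within distance $\eta$ of the ends. Then $U$ contains a $C^\infty$-foliation.
\end{lem}

\begin{proof}
For a vertex $s$ put $I_s=(-\eta,\eta)$. For any other simplex $s$, with long edge $e$, put $I_s=(-\eta,l_e+\eta)$. The parameter on $e$ extends to a first integral $z_s$ with values in $I_s$ on a neighbourhood of $s$; near the two extreme vertices we use the functions $z_v$.

Let $s$ be a face of $s'$. Near $s$ we have $z_{s'}=\iota_{s's}\circ z_s$, where the embedding $\iota_{s's}:I_s\to I_{s'}$ is composed of translations and of the maps $f_T$, extended as translations beyond their ends. The same formulas with $f'$ in place of $f$ give smooth embeddings $\iota'_{s's}$. By flatness, $\iota'_{s''s'}\circ\iota'_{s's}=\iota'_{s''s}$.

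Choose a smooth partition of unity $(\chi_s)$ such that $\chi_s$ is supported close to $s$, and such that two supports meet only if one simplex is a face of the other. Let $\alpha$ be the continuous defining form of $\FF$ which equals $1$ on the generator of the flow.

For $p$ near the support of $\chi_s$ and $t$ near $z_s(p)$, let $\tau_s(p,t)$ be the flow time from $p$ to the plaque $\{z_s=t\}$. This function is strictly increasing in $t$. Its differential $d_p\tau_s$ in the first variable is continuous. For $t=z_s(p)$ we have $\tau_s=0$ and $d_p\tau_s=-\alpha$. By convolution we obtain a smooth function $\widehat\tau_s$ with $\partial_t\widehat\tau_s>0$ such that $\widehat\tau_s$ and $d_p\widehat\tau_s$ are uniformly close to $\tau_s$ and $d_p\tau_s$.

Given a point of $M$, let $s$ be the smallest simplex such that the point lies in the support of $\chi_s$. Near this point put
$$
\Phi(p,t)=\sum_{s'\supset s}\chi_{s'}(p)\,\widehat\tau_{s'}\big(p,\iota'_{s's}(t)\big).
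$$
Then $\partial_t\Phi>0$. If the approximations are good enough and $\delta$ is small, then $\Phi(p,\cdot)$ changes sign in an arbitrarily small interval around $z_s(p)$. Its zero $z'_s(p)$ is a smooth function of $p$. These functions are related by the maps $\iota'_{s's}$. At the zero,
$$
d_p\Phi=\sum\chi_{s'}\,d_p\widehat\tau_{s'}+\sum\widehat\tau_{s'}\,d\chi_{s'}
$$
is close to $-\alpha$. Hence the $z'_s$ are submersions, and they define a smooth foliation in $U$.
\end{proof}

\subsection{Ribbons and the proof of Proposition~\ref{p:handles}}

Fix a neighbourhood $U$ of $T\FF$.

\smallskip
{\bf Step 1: Product regions.} A leaf of a minimal set which contains a handle accumulates on it, so it contains a disjoint parallel copy. Joining the two by a band gives a surface of genus two with connected boundary and trivial holonomy. Choose one such surface in each minimal set.

Take a fine triangulation whose vertices avoid the leaves of these surfaces. After a small isotopy in its leaf, each surface is a union of normal discs. Let $\Sigma$ be the union of the surfaces. Choose a product neighbourhood $\Sigma\times[-2,2]$ whose levels are unions of normal discs. We take it so thin that the normal discs which touch a level from outside contain no vertex and do not belong to any level. Every leaf contains levels $\Sigma_j\times\{t\}$, with $\Sigma_j$ a component of $\Sigma$ and $t$ arbitrarily close to $0$.

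Choose the parameters on the edges so that on $\Sigma\times[-2,2]$ they are smooth functions of the product coordinate with positive derivative. Then the maps $f_T$ are smooth near their ends and on the arcs of $\Sigma\times[-2,2]$. We will start from a system $f'$ of diffeomorphisms which agrees with $f$ on these fixed sets. It can be chosen as close to $f$ as we wish.

Let $X$ be the disjoint union, over all tetrahedra, of the interiors of their long edges. We identify $X$ with the set of normal discs and regard $E=(E_\Delta)$ as a diffeomorphism of $X$. For $f'$ as above, $E$ is supported in a compact set $K\subset X$ which is independent of $f'$ and contains no disc of $\Sigma\times[-1,1]$.

\smallskip
{\bf Step 2: Ribbons.} Choose small flow boxes around the vertices. They should contain no disc of $K$ and miss all discs touching $\Sigma\times[-2,2]$. There is a small $\eta>0$ such that, in each triangle, all normal arcs within parameter distance $\eta$ of the ends lie in these boxes. Call the other arcs {\em allowed}.

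Let $\delta$ be given by Lemma~\ref{l:realize}. Choose an open interval $0\in J\subset(-1,1)$ such that $\Sigma\times J$ meets the edges in intervals shorter than $\delta$.

A {\em ribbon of length $n$} is a sequence $D_n,\dots,D_0$ of normal discs such that
\begin{itemize}
\item consecutive discs share an allowed arc,
\item $D_0$ lies in $\Sigma\times J$, and
\item no other disc of the sequence lies in $\Sigma\times[-1,1]$.
\end{itemize}
Let $X_n\subset X$ be the set of discs at which a ribbon of length at most $n$ starts. These sets are open.

Every disc of $K$ lies in some $X_n$. Indeed, its leaf meets $\Sigma\times J$, and the leaf remains connected when the small boxes are removed. If a path in the leaf enters $\Sigma_j\times\{t\}$ with $t\in[-1,1]\setminus J$, then it can be led around this surface because $\partial\Sigma_j$ is connected. By compactness, $K\subset X_N$ for some $N$.

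\smallskip
{\bf Step 3: Transport of the holonomy.} Let $I\subset X$ be a compact interval of discs in a tetrahedron $\Delta$ which meet a face $T$ in allowed arcs. Let $I'$ be the interval of adjacent discs on the other side of $T$. Suppose that $f'$ is close to $f$ and that $h$ is a diffeomorphism supported in $I$.

The map $f'_T$ occurs exactly once in \eqref{e:error}. So we can change it near the arcs of $I$ in such a way that $E_\Delta$ becomes $h^{-1}\circ E_\Delta$. The only other effect is that the holonomy of the adjacent tetrahedron is composed on the left with a diffeomorphism supported near $I'$. All changes are uniformly small if $h$ is. We say that $h$ has been {\em pushed across} $T$.

Assume inductively that $E$ is supported in a fixed compact set $K_n\subset X_n$, $n\ge1$. Cover $K_n\setminus X_{n-1}$ by the interiors of finitely many intervals $I_1,\dots,I_r$ as above, which contain no disc of $\Sigma\times[-1,1]$ and satisfy $I_k'\subset X_{n-1}$. After refining the cover we may assume that no $I_k$ meets any $I'_l$.

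If $E$ is uniformly close to the identity, then by cutting it off we can write
$$
E=h_1\circ\dots\circ h_r\circ h_0 .
$$
Here all factors are uniformly small diffeomorphisms, $h_k$ is supported in $I_k$ for $k\geq 1$, and $h_0$ is supported in a fixed compact subset of $X_{n-1}$. Push $h_1,\dots,h_r$ in turn across the corresponding triangles. The new factors commute with $h_1,\dots,h_r$. Thus the new holonomy is small and is supported in a fixed compact set $K_{n-1}\subset X_{n-1}$.

The number of steps and all intervals were fixed before $f'$. If $f'$ is close enough to $f$ at the start, then the whole procedure can be carried out, and the result is $\delta$-close to $f$. The holonomy is now supported in $\Sigma\times J$. On the arcs of $\Sigma\times J$, the system $f'$ differs from $f$ only along $\partial\Sigma\times J$, and there by elements of the group $G=\Diff^\infty_c(J)$.

\smallskip
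{\bf Step 4: Absorption.} Use the product structure to regard $f'$ on $\Sigma\times J$ as a labelling of the oriented arcs of $\Sigma$ by elements of $G$. Every element of $G$ is a product of two commutators. This follows from the Mather--Thurston theorem \cite{Th2}, see \cite{BIP,Ts}.

We apply this to the product of the labels around $\partial\Sigma_j$. As $\Sigma_j$ has genus two, this product is the boundary value of a homomorphism $\pi_1(\Sigma_j)\to G$. Hence the interior arcs can be relabelled so that the product around every normal disc is trivial.

The resulting system is smooth and flat. It is $\delta$-close to $f$ by the choice of $J$, and it has not been changed within distance $\eta$ of the ends. Lemma~\ref{l:realize} completes the proof. \qed

\section{Creating handles}\label{s:create}

In Sections \ref{s:create} and \ref{s:fan} we assume that $\FF$ has no invariant transverse measure.

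\subsection{Lines and strips}

Let $\Lambda$ be a minimal set and $\gamma$ a contracting loop in a leaf $L_0\subset\Lambda$. Choose a side of $\gamma$ such that the component $L_0^+$ of $L_0\setminus\gamma$ on that side is unbounded.

A {\em line} for $\gamma$ is a smooth, oriented, properly embedded copy $\ell$ of $\R$ in a leaf of $\Lambda$, disjoint from $\gamma$, both ends of which run along spirals of $\gamma$. Its closure in $M$ is $\ell\cup\gamma$.

The parallel copies of a spiral are spirals, and two distinct spirals have disjoint families of nearby spirals. Therefore $\ell$ has pairwise disjoint parallel copies $\ell_y$, where the {\em height} $y$ ranges over a small open interval $W_0\ni0$ and $\ell_0=\ell$. For $W\subset W_0$ we call
$$
\sigma_W=\bigcup_{y\in W}\ell_y
$$
a {\em strip}. It has a left and a right side. A compact subset of a leaf meets only finitely many of the lines $\ell_y$.

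Let $\gamma^+\subset L_0^+$ be a curve parallel to $\gamma$ on the chosen side. We take it so close to $\gamma$, and $W_0$ so small, that the annulus between $\gamma$ and $\gamma^+$ misses $\sigma_{W_0}$.

\begin{defn}
A side of $\sigma_W$ is {\em visible} if there is a path in $L_0^+$ which starts on $\gamma^+$, meets $\sigma_W$ only in its endpoint, and arrives there from that side. This applies in particular to a single line. The line $\ell$ is {\em bilateral} if there are heights $y,y'$ arbitrarily close to $0$ such that the left side of $\ell_y$ and the right side of $\ell_{y'}$ are visible.
\end{defn}

\begin{lem}\label{l:dense}
For $a,b\in W_0$, the component $Q$ of $L_0^+\setminus(\ell_a\cup\ell_b)$ containing $\gamma^+$ is dense in $\Lambda$.
\end{lem}

\begin{proof}
If neither line is adjacent to $Q$, then $Q=L_0^+$ and the claim follows from (b). Otherwise $Q$ contains a one-sided collar of a line. The two ends of this line follow $\gamma$ with opposite orientations. Along one of them the collar therefore lies on the same side as $\gamma^+$. Hence $Q$ contains a ray which spirals towards $\gamma^+$.

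The set $C=\gamma\cup\ell_a\cup\ell_b$ is compact in $M$. Any path in $Q$ starting on $\gamma^+$ misses $C$, so its parallel copies which start far out on the ray lie in $Q$. Thus $Q$ accumulates transversely on each of its points. It follows that $\overline Q$ meets some transversal in an uncountable set. So $\overline Q$ contains a point of a leaf $L$ disjoint from $C$. Taking parallel copies of paths in $L$ we get $L\subset\overline Q$, and hence $\Lambda\subset\overline Q$.
\end{proof}

\begin{lem}\label{l:visible}
If $\ell$ is bilateral, then every neighbourhood of $0$ contains an open interval $W$ such that both sides of $\sigma_W$ are visible.
\end{lem}

\begin{proof}
We may assume that the neighbourhood is $W_0$. Consider the intervals $(a,b)$ with $a,b\in W_0$ whose strip meets $\Lambda$. They form a connected space.

By Lemma~\ref{l:dense} there is a path in $L_0^+$ from $\gamma^+$ to $\sigma_{(a,b)}$ which avoids $\ell_a$ and $\ell_b$. Stop it when it first meets the strip. It then shows that one side is visible, and it does so for all nearby intervals as well. If no interval had two visible sides, then the visible side would be locally constant, hence constant. But for bilateral $\ell$, small intervals around $y$ and $y'$ have different visible sides.
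\end{proof}

\subsection{Shearing along a strip}

Thicken $\ell$ in its leaf to a thin band $\ell\times[-1,1]$, with $\ell\times\{-1\}$ on the left. Along the two ends, the band should consist of parallel copies of a fixed thin collar of $\gamma$ not containing $\gamma^+$. For small $W_0$ the parallel copies of the band are disjoint and form a {\em thick strip}.

Let $k$ be a homeomorphism of $W_0$ with compact support. Let $\chi:[-1,1]\to[0,1]$ be a smooth function which is $0$ near $-1$ and $1$ near $1$. Write $G(s,r,y)$ for the flow time from the point $(s,r)$ of the band to its copy at height $y$. Replace this copy by the graph of
$$
(1-\chi(r))\,G(s,r,y)+\chi(r)\,G(s,r,k(y)).
$$
This joins the left side at height $y$ to the right side at height $k(y)$.

The result is a foliation $\FF_k$, the {\em shear} of $\FF$ by $k$. Near $\gamma$ the construction is the same as interpolating across the collar between the identity and a single homeomorphism of a transversal. That homeomorphism consists of conjugates of $k^{\pm1}$ on disjoint intervals converging to $\gamma$. So $\FF_k$ has the required regularity there, too. As the support of $k$ shrinks to $0$, the plaques and the tangent planes of $\FF_k$ converge uniformly to those of $\FF$.

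\begin{lem}\label{l:shear}
If $\ell$ is bilateral, then there are homeomorphisms $k$ supported arbitrarily close to $0$ such that the leaf of $\FF_k$ through $\gamma^+$ is not compact and contains a handle.
\end{lem}

\begin{proof}
Let $W$ be as in Lemma~\ref{l:visible}. Push the two paths off the thick strip over $W$ and combine them into an embedded tripod $Y\subset L_0^+$. One endpoint of $Y$, the root, lies on $\gamma^+$. The second lies on the left side of the thick strip at a height $x\in W$, and the third on the right side at a height $y\in W$. Apart from these endpoints, $Y$ avoids $\gamma^+$ and the thick strip. After shrinking $W$ slightly, the same holds for the closure of the thick strip.

Let $\rho$ be a ray which spirals towards $\gamma^+$ and starts very close to it. Each time $\rho$ passes over the root of $Y$, attach a parallel copy of $Y$. We obtain disjoint tripods $Y_1,Y_2,\dots$, all on the same side of $\rho$. They end on the left and right side of the thick strip at heights $x_n$ and $y_n$. These sequences converge to $x$ and $y$, and they are strictly monotone in the same direction. Hence there is $k$, supported in $W$, with
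$$
k(x_1)=y_3,\qquad k(x_2)=y_4,\qquad k(x)=y_5 ,
$$
and we are free to prescribe the germs of $k$ at $x_1$ and $x_2$.

The ray and the tripods lie in leaves of $\FF_k$. A neighbourhood of the tree formed by $Y_1,\dots,Y_4$ and an arc of $\rho$ is a disc. Along its boundary the endpoints $x_1,x_2,y_3,y_4$ appear in this cyclic order. The shear attaches two bands to the disc, one from $x_1$ to $y_3$ and one from $x_2$ to $y_4$. They are interleaved, so the result is a torus with one boundary component.

Choose the germs of $k$ at $x_1$ and $x_2$ to be the holonomies of $\FF$ along the tree from $x_1$ to $y_3$ and from $x_2$ to $y_4$. Then this surface has trivial holonomy. Finally, $k(x)=y_5$ connects $\gamma^+$ to $\rho$ through $Y$ and $Y_5$. So the leaf of $\gamma^+$ contains both the handle and the ray $\rho$.
\end{proof}

\begin{prop}\label{p:bilateral}
If every minimal set of $\FF$ contains a bilateral line, for some contracting loop and some choice of side, then $\FF$ is approximable.
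\end{prop}

\begin{proof}
For each minimal set choose such a line. Let $g$ be the holonomy along the corresponding curve $\gamma^+$, on a transversal $[0,b]$ on the contracting side such that $g(t)<t$ for $t\in(0,b]$. The interval $(0,b)$ meets the minimal set. By compactness, finitely many of these intervals meet all leaves of $\FF$. Let $\gamma_1^+,\dots,\gamma_m^+$ be the corresponding curves. They lie in distinct minimal sets, so sufficiently thin strips do not interfere with each other.

Apply Lemma~\ref{l:shear} to each of the $m$ lines with very small support, and call the result $\FF'$. By compactness, every point of $M$ is joined to one of the intervals $(0,b)$ by a leafwise path of bounded length, and this property persists for $\FF'$. The holonomy of $\FF'$ along $\gamma_j^+$ is uniformly close to that of $\FF$. The two agree on a neighbourhood of $0$ which does not depend on the shear. So the holonomy is still a contraction of $[0,b]$.

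Hence the closure of every leaf of $\FF'$ contains one of the curves $\gamma_j^+$. Thus $\FF'$ has at most $m$ minimal sets. Each of them contains a handle and is not a compact leaf. By Proposition~\ref{p:handles}, $\FF'$ is approximable. Since $\FF'$ is arbitrarily close to $\FF$, so is $\FF$.
\end{proof}

\section{Minimal sets without bilateral lines}\label{s:fan}

Theorem~\ref{t:general} follows from Proposition~\ref{p:bilateral} and the next statement.

\begin{prop}\label{p:fan}
A minimal set $\Lambda$ which contains no bilateral line has a fan.
\end{prop}

For the rest of this section we assume that $\Lambda$ contains no bilateral line, for any contracting loop and any choice of side.

\subsection{Leaves containing contracting loops}

\begin{lem}\label{l:finite}
A leaf $L_0\subset\Lambda$ which contains a contracting loop $\gamma$ has finitely generated fundamental group.
\end{lem}

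\begin{proof}
Otherwise we can choose $L_0^+$ of infinite type. Then $L_0^+$ has positive genus, or $L_0$ has at least two ends in $L_0^+$. In both cases there is a simple closed curve $c\subset L_0^+$ such that all components of $L_0^+\setminus c$ are unbounded. By (S3) there is a line $\ell\subset L_0^+$ which crosses $c$ exactly once. It does not separate $L_0^+$, so both of its sides are visible. This is a contradiction.
\end{proof}

\begin{lem}\label{l:two}
At least two leaves of $\Lambda$ contain contracting loops.
\end{lem}

\begin{proof}
Let $\gamma\subset L_0$ be a contracting loop and let $K$ be the compact core of $L_0$. By (S3) the leaf $L_0$ contains a spiral. Let $\beta:\R\to L_0$ be a geodesic which is backward asymptotic to $\gamma$ and forward asymptotic to this spiral. It is not contained in $K$, and in $M$ it converges to $\gamma$ in both directions.

Fix a transversal through a point $p\in\gamma$, with $p$ at height $0$ and the contracting side positive. Choose $t_0\ll0\ll t_1$ such that $\beta(t_0)$ and $\beta(t_1)$ are close to $p$. The holonomy $H$ along $\beta|_{[t_0,t_1]}$ satisfies $H(0)>0$. For fixed $t_0$, small $\eps$ and large $t_1$, we have $H([0,\eps])\subset(0,\eps)$, and the parallel copies involved stay close to $\beta$.

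The points $H^n(0)\in\Lambda$ increase to a fixed point of $H$. The loop through this point is active. It has small curvature and a small corner, so it is homotopic to a closed geodesic which passes close to every point of $\beta([t_0,t_1])$. Since $K$ is closed in $M$, this geodesic is not contained in $K$ when the choices are good enough. So it lies in a leaf $L\ne L_0$.

Lemma~\ref{l:loop} now gives contracting loops arbitrarily close to a closed curve in $L$. They miss $K$, so they do not lie in $L_0$.
\end{proof}

\subsection{Lines crossing a geodesic}

\begin{lem}\label{l:cross}
Let $\gamma$ be a contracting loop and let $L\subset\Lambda$ be a leaf not containing $\gamma$. Let $\eta\subset L$ be either
\begin{itemize}
\item[(i)] any geodesic, if $L$ is a plane, or
\item[(ii)] a simple closed geodesic such that all components of $L\setminus\eta$ are unbounded.
\end{itemize}
Then there is a line $\ell\subset L$ which meets $\eta$ once, transversely, and is not asymptotic to $\eta$.
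\end{lem}

\begin{proof}
Case (ii) follows from (S2) and (S3). In case (i) it suffices to find, in each of the two open arcs at infinity determined by $\eta$, the endpoint of a spiral.

Suppose that one arc contains no such endpoint. Fix $q\in\eta$. Consider a ball of radius $R$ whose centre lies far out on the perpendicular from $q$ towards this arc. By (S1), every spiral which meets this ball passes through a fixed compact neighbourhood of $q$. By (S2), the number of these spirals is bounded independently of $R$. Each of them meets the ball in a set of length $O(R)$.

By (b), every point of $L$ lies within a bounded distance of a spiral. So the area of the ball is $O(R)$. This is false for large $R$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:fan}}

Call a set of unit vectors tangent to the leaves of $\Lambda$ {\em saturated} if, in the universal cover of each leaf, it consists of all vectors pointing to some set of ideal points. Let $V$ be a minimal non-empty closed saturated set. Its projection to $\Lambda$ is closed and a union of leaves, so it is all of $\Lambda$. If $V$ contains only one vector at each point, then it is the graph of a fan.

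Assume instead that $V$ contains at least two vectors at some point of a leaf $L$. The corresponding set $V_L$ of ideal points of $\widetilde L$ is closed and $\pi_1(L)$-invariant.
\begin{itemize}
\item If $L$ is a plane, let $\eta$ be a geodesic joining two points of $V_L$.
\item Otherwise $V_L$ contains the limit set of $\pi_1(L)$. Let $\eta$ be a simple closed geodesic, non-separating if $L$ has positive genus. It satisfies (ii) of Lemma~\ref{l:cross}.
\end{itemize}
In both cases the two unit vectors tangent to $\eta$ at any of its points lie in $V$.

By Lemma~\ref{l:two} there is a contracting loop $\gamma$ in a leaf $L_0\ne L$. By Lemma~\ref{l:finite}, $L_0$ has a compact core $K$, and we can choose $L_0^+$ so that it contains a funnel $\mathcal E$. Let $\ell$ be given by Lemma~\ref{l:cross}. Let $q=\ell\cap\eta$ and let $v$ be one of the two unit vectors tangent to $\eta$ at $q$. We claim that for heights $y$ arbitrarily close to $0$ the side of $\ell_y$ into which $v$ points is visible. The same then holds for $-v$, so $\ell$ is bilateral. This contradiction will prove the proposition.

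The set $V_{L_0}$ contains a point of the limit set of $\pi_1(L_0)$. So at every point of $\mathcal E$ there is a vector of $V$ pointing to a limit point. Consider the accumulation points of such vectors as their base points go to infinity in $\mathcal E$. They form a non-empty closed saturated subset of $V$, which equals $V$ by minimality.

Hence $v$ is the limit of vectors $v_n$, based at points $q_n\in\mathcal E$, whose geodesic rays enter the $1$-neighbourhood $K_1$ of $K$ in $L_0$. Moving $q_n$ slightly in its plaque, we may assume that $q_n\in\ell_{y_n}$. Then $y_n\to0$, and $y_n\neq0$ because $L\ne L_0$.

The compact set $K_1$ meets only finitely many of the lines $\ell_y$. So for large $n$ the line $\ell_{y_n}$ lies in $\mathcal E\setminus K_1$. It cuts off a half-plane $P_n\subset \mathcal E\setminus K_1$, and its side facing away from $P_n$ is visible.

It remains to show that $v_n$ points out of $P_n$. Identify the universal covers of the leaves, pointed at $q_n$ and $q$, with the hyperbolic plane. The lifts of $\ell_{y_n}$ through the base point are uniform quasi-geodesics by (S1). They converge to the lift of $\ell$ in $C^1$ on compact sets, and hence also in the closed disc. The rays of the $v_n$ converge to the ray of $v$. In the closed disc, this ray meets the lift of $\ell$ only in its initial point, and transversely.

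So for large $n$ the lifted ray of $v_n$ stays on one side of the lift of $\ell_{y_n}$. As the ray reaches the preimage of $K_1$, this is not the side of $P_n$. \qed

\section{Fans and Anosov flows}\label{s:anosov}

Let $\FF$ have no invariant transverse measure, and let $\Lambda$ be a minimal set with a fan $Z$. The orbits of $Z$ are geodesics in the leaves and define a continuous flow on $\Lambda$.

\begin{lem}\label{l:expand}
There is $\eps>0$ with the following property. Let $I$ be a transversal whose interior meets $\Lambda$, and let $p\in I\cap\Lambda$. When $I$ is transported by holonomy along the forward orbit of $p$, its length does not stay below $\eps$.
\end{lem}

\begin{proof}
Suppose that it does. Let $p'\in I\cap\Lambda$, and consider the parallel copy of the forward orbit of $p$ which starts at $p'$. Since $Z$ is uniformly continuous, this curve makes a small angle with $Z$ if $\eps$ is small. In the upper half-plane model $Z$ is vertical, so the curve stays within a bounded distance of the forward orbit of $p'$. Hence, for a lift $\widetilde I$, any two forward orbits starting in $\widetilde I\cap\widetilde\Lambda$ are at finite Hausdorff distance in $\widetilde M$.

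Apply Corollary~\ref{c:pingpong} to a small interval $J\subset I$. Each $g_i$ acts on a leaf through $\widetilde J$ as a hyperbolic isometry which fixes the ideal point of the fan. The forward orbits in this leaf are therefore asymptotic to a half of the axis of $g_i$. So a half-axis of $g_1$ is at finite Hausdorff distance from a half-axis of $g_2$. By proper discontinuity, $g_1^a=g_2^b$ for some $(a,b)\neq(0,0)$. This contradicts Corollary~\ref{c:pingpong}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:minimal}]
Suppose first that $\FF$ has an invariant transverse measure. By minimality it has full support and no atoms. Use it to define the functions $z_v$ and the parameters on the edges in Section~\ref{s:handles}. Then every $f_T$ is a translation, and Lemma~\ref{l:realize} with $f'=f$ shows that $\FF$ is approximable.

If there is no invariant measure and $\FF$ is not approximable, then $M$ has a fan by Theorem~\ref{t:general}. Its flow is expansive. Indeed, suppose that two orbits stay very close for all times after a reparametrization. By Lemma~\ref{l:expand} they lift to the same leaf in $\widetilde M$, where they are geodesics at bounded distance from each other. So they coincide, and the time shift is small.

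A non-singular expansive flow on a closed $3$-manifold is topologically pseudo-Anosov, by T.~Inaba and S.~Matsumoto \cite{IM} and M.~Paternain \cite{Pa}. Orbits in one leaf of $\FF$ are forward asymptotic. Hence the weak stable foliation is $\FF$, there are no singular orbits, and the flow is topologically Anosov, cf.~\cite{BFP}. It is transitive because $\FF$ is minimal.

By a theorem of M.~Shannon \cite{Sh}, a transitive topological Anosov flow on a closed oriented $3$-manifold is orbit equivalent to a smooth Anosov flow. The orbit equivalence maps $\FF$ to its weak stable foliation.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{Atoroidal manifolds}

In this subsection $M$ is irreducible and contains no embedded incompressible torus. We show that a proper minimal set with a fan can be traded for a minimal foliation.

\begin{lem}\label{l:regions}
Let $\FF$ be a foliation of $M$ without an invariant transverse measure, and let $\Lambda\neq M$ be a minimal set with a fan. The completion of each component of $M\setminus\Lambda$ is either a product of a leaf with an interval, or a bundle over the circle whose fibre is an ideal polygon with $2n\ge4$ sides. The second case occurs only finitely often.
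\end{lem}

\begin{proof}
By Dippolito's decomposition \cite{Di,CC}, all but finitely many of these regions are products. Each region is the union of a compact nucleus $N$ and finitely many arms, which are products along the flow. The boundary leaves are planes and annuli. So we can enlarge $N$ until every arm is the product of a half-open annulus with an interval.

Then $\partial N$ consists of discs and essential annuli in the boundary leaves, joined by transverse annuli. Since the leaves are $\pi_1$-injective, a component $S$ of $\partial N$ is either a sphere containing two such discs, or a torus containing a curve which is essential in $M$. By our assumptions on $M$, the surface $S$ bounds a ball or a solid torus, respectively.

Push $S$ slightly into $N$. By Corollary~\ref{c:pingpong}, the fundamental group of the side containing $\Lambda$ has non-cyclic image in $\pi_1(M)$. So the ball or solid torus lies on the other side, and it is $N$.

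A ball gives a product region. A solid torus gives a bundle of ideal polygons. Along consecutive sides the coorientation points alternately into and out of the region. So the number of sides is even, and a bundle with two sides is a product.
\end{proof}

\begin{prop}\label{p:surgery}
Under the assumptions of Lemma~\ref{l:regions}, $M$ carries a minimal topological foliation.
\end{prop}

\begin{proof}
{\bf Step 1: A singular foliation.} Decompose each ideal polygon, invariantly under the monodromy, into a star with $2n$ rays running out of the cusps and $2n$ collars. Each collar joins one side to the union of two adjacent rays. Call a boundary leaf {\em upper} if the coorientation points out of the region along it.

In each polygon bundle choose one upper boundary leaf and call it {\em preferred}. By Lemma~\ref{l:expand}, applied to its closed orbit, its holonomy on the side of $\Lambda$ has no fixed point near the leaf. Orient the base circle so that this holonomy is contracting.

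The bundles of collars of the other upper boundary leaves will be called {\em layers}. Collapse the interval fibres of all product regions and of all bundles of collars which are not layers. This is the usual blow-down of product regions \cite{Ca3}, and it does not change the topological type of $M$. Let $\Lambda_0$ be the image of $\Lambda$. Its complement is the union of the open layers.

Each layer is the product of an annulus with an interval. Foliate it by the suspension of a homeomorphism without interior fixed points, chosen so that the leaves approach the star in the positive direction of the base circle.

We obtain a foliation $\FF_0$ with finitely many singular circles, the centres of the stars. A disc transverse to such a circle has $2n$ sectors. Every second sector is upper, and all upper sectors have contracting holonomy in the same direction.

\smallskip
{\bf Step 2: Surgery.} A neighbourhood of a singular circle is a disc bundle over $\R/\Z$. In each upper sector of the bundle choose a {\em wall}, that is, a transverse annulus which meets the discs in radial arcs starting at the centre.

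Pass to the infinite cyclic cover of the neighbourhood, with coordinate $\theta\in\R$ on the base. There we have $n$ walls. Each is foliated by graphs over the $\theta$-axis which converge to the singular line as $\theta\to\infty$. On each wall, parametrize these graphs by a number $u\in\R$ which increases with the coorientation, in such a way that the generating deck transformation adds $1$ to $u$. We specify $u$ further in Step 3. After adding a large constant to $u$, we truncate each wall to the region $\{\theta\ge u\}$.

Cut along the walls. Then glue each side of a wall to the side of the neighbouring wall which faces it, by matching the coordinates $(\theta,u)$. In each disc this opens a slit shaped like a star and closes it again as the dual star. So the manifold does not change.

The result is a non-singular topological foliation $\FF_1$. Indeed, each of the $n$ copies of the singular line is now surrounded by one lower sector and two halves of upper sectors. The $n$ outer edges $\{\theta=u\}$ have become a single transverse curve, around which $n$ slit foliated boxes are glued cyclically. Its image in $M$ is a closed transverse curve $C\cong\R/\Z$, parametrized by $u$.

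\smallskip
{\bf Step 3: Minimality.} Every leaf of $\FF_1$ is a union of {\em pieces}. A piece is a regular leaf of $\FF_0$, or a half-leaf bounded by a singular circle, slit along a locally finite family of disjoint rays. Pieces are connected. The closure of each piece contains all of $\Lambda_0$ outside the walls. For the pieces in $\Lambda_0$ this follows from (b), and the pieces in a layer accumulate on its upper boundary leaf. If there are no layers, then $\FF_1$ is therefore minimal.

If there are layers, we choose $u$ with more care. The rays in a wall in $M$ form a circle $\R/p\Z$, where $p$ is the order of the monodromy of the polygon. For the wall in a layer, this circle is the space of interior leaves of the layer, and we choose $u$ arbitrarily.

For the wall of a preferred leaf, the rays outside $\Lambda_0$ form a dense union of disjoint open intervals. Each of these intervals covers the leaf space of a layer with infinite degree. Subdivide the intervals into fundamental domains for these coverings. On each fundamental domain, define $du$ as the pullback of the form $du$ of the layer, multiplied by a positive constant at most $1/2$. Choose the constants so that the total mass is $p$, and give no mass to the rays in $\Lambda_0$. This defines $u$, and now all these coverings expand lengths by a factor of at least $2$.

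Let $B$ be a non-empty closed union of leaves of $\FF_1$. It contains all pieces in $\Lambda_0$, so it meets every curve $C$. Suppose that $B$ does not contain all these curves, and let $I$ be a longest arc in their complement of $B$. The arc $I$ corresponds to an interval of rays in the wall of a preferred leaf. These rays lie outside $\Lambda_0$. So they lie in the leaves of one layer, and the corresponding pieces miss $B$. These pieces meet the wall of that layer in an interval of rays which is at least twice as long as $I$. This gives a longer arc in the complement of $B$, a contradiction.

Hence $B$ contains all curves $C$. Every piece in a layer meets one of them, so $B=M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
If $b_1(M)>0$, take a norm minimizing surface without sphere or torus components in a non-zero homology class. By Theorem 5.5 of \cite{Ga}, it is a union of leaves of a taut foliation which is $C^\infty$ except possibly along torus components of the surface. Here there are none.

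Now let $b_1(M)=0$ and let $\FF$ be a taut foliation. By \cite{Ca1} we may assume that its leaves are smooth. An invariant transverse measure would define a real cohomology class which is positive on some closed transverse curve, so there is none. If no minimal set has a fan, then Theorem~\ref{t:general} and (a) give a taut $C^\infty$-foliation.

Otherwise either $\FF$ is minimal, or Proposition~\ref{p:surgery} provides a minimal topological foliation. In both cases we smooth the leaves and apply Theorem~\ref{t:minimal}.
\end{proof}

\subsection{Further consequences}

The weak stable foliation of an Anosov flow has only planes and annuli as leaves. It also has a nowhere vanishing tangent vector field. So Theorem~\ref{t:minimal} has the following consequence.

\begin{cor}
A minimal foliation of a closed $3$-manifold is approximable if its Euler class is non-zero, or if one of its leaves has non-abelian fundamental group.
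\end{cor}

A closed hyperbolic $3$-manifold carries only finitely many Anosov flows up to orbit equivalence. This was recently proved by J.~Bowden and V.~Colin \cite{BC} and by D.~Gabai and L.~Q.~Li \cite{GL}. Combining their result with Theorem~\ref{t:minimal} we obtain:

\begin{cor}
On a closed hyperbolic $3$-manifold, the minimal foliations which are not $C^0$-limits of taut $C^\infty$-foliations fall into finitely many homeomorphism classes.
\end{cor}

\end{document}
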